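\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*),font=\normalfont}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rk}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Wb}{\mathbf{W}}
\newcommand{\Xb}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\vglue30pt
\centerline{\Large\bf L\'evy flat disks and signed growth-fragmentations}
\bigskip\bigskip

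{\leftskip=2truecm \rightskip=2truecm \baselineskip=15pt \small
\noindent{\slshape\bfseries Summary.}
A flat disk is a polygon which is allowed to overlap itself. We consider a uniformly chosen flat disk with many heavy-tailed sides, equipped with its intrinsic metric. We prove that it has a Gromov--Hausdorff scaling limit as soon as the random walk formed by its sides converges to a planar L\'evy bridge from a large class, and that the limit depends only on this bridge. This yields a new family of random surfaces, including one for each isotropic stable process. When the bridge has a stable real part and a Brownian imaginary part, slicing the disks at heights gives the signed growth-fragmentations of Da Silva \cite{DS}. A negative mass is then a piece of surface which hangs downwards.
\par}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

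Growth-fragmentations describe masses which fluctuate and split in two. Their best known instances come from random surfaces. Bertoin, Budd, Curien and Kortchemski \cite{BBCK} showed that, when a large Boltzmann planar map is explored, the perimeters of the unexplored regions form a self-similar growth-fragmentation, whose parameter $\theta\in(\frac12,\frac32]$ reflects the tail of the face degrees.

A\"id\'ekon and Da Silva \cite{AD} met the case $\theta=1$ in a half-planar Brownian excursion, by recording the displacements of its sub-excursions above a horizontal line. These displacements come with both signs. Da Silva \cite{DS} developed a theory for such signed masses, and obtained a whole family of examples by letting the real part of the excursion be an $\alpha$--stable process, with $\alpha=2\theta\in(1,2)$. In this family only the positive masses have been related to a surface, and only when the stable process has no positive jumps. One would like to know which random surface has the entire signed process as its slices.

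For $\theta=1$, the answer came from Jackiw--Teitelboim gravity. Ferrari \cite{Fer} proposed to define this theory through random \emph{flat disks}, that is, polygons immersed in the plane. Budd \cite{Budd} enumerated a model of this kind. Ang \cite{Ang} then proved that a model of rectilinear disks converges, in a conformal sense, to the surface predicted by Ferrari, and that this surface is explored by the process of \cite{AD}. These works concern one universality class, which is the analogue of the Brownian map. For planar maps, heavy tails are known to produce a continuum of other classes \cite{LGM,CMR}. To our knowledge, nothing was known in this direction for flat disks.

\bigskip

In this paper we construct the heavy-tailed scaling limits of flat disks and prove that they are universal. Take $n$ random vectors in general position with zero sum. Exactly $(n-2)!$ flat disks have these vectors as their sides, and we pick one uniformly. Suppose that the vectors, added in a random order, converge to the bridge of a planar L\'evy process. Our main result (Theorem \ref{thm:main}) is that the disk, with its intrinsic metric and its immersion in the plane, converges to a random compact surface whose law depends only on the bridge. No moment assumption is made and no subsequence is needed. The L\'evy process need not be self-similar. It must satisfy some regularity conditions, and one of its coordinates must have no Gaussian part. This covers the isotropic stable processes of every index in $(0,2)$, as well as the stable-Brownian processes of \cite{DS}. For the latter we answer the question above (Theorem \ref{thm:slice}): the signed lengths of the horizontal chords at a given depth converge to the signed growth-fragmentation of \cite{DS}.

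The proof rests on a bijection between flat disks and weighted plane trees. The tree depends only on the vertical components of the sides, and the horizontal components merely select one corner at each node. Two families of sides with the same vertical components can therefore be coupled so that their disks consist of almost the same trapezoids. The two disks are close unless they have a narrow neck, and we exclude necks by path properties of L\'evy processes. The same argument applies with the two coordinates exchanged. Any two models can then be compared by changing one coordinate at a time, and we never have to identify the limit of the tree.

\bigskip

\textbf{Related work.} The number $(n-2)!$ is not new. It counts polynomials with generic fixed-point multipliers \cite{Sug}, meromorphic differentials with one zero and generic residues \cite{GT}, and bicoloured plane trees with generic weights, for which we refer to \cite{LS} and the references there. The trees of Section \ref{sec:trees} are close to the decorated trees of \cite{GT}, and their coding by permutations is in the spirit of \cite{LS}. Budd \cite{Budd} announces bijections between tiled flat disks and lattice walks, and Ang \cite{Ang} reports concurrent work of Budd and Curien on metric scaling limits of flat disks. We do not treat the Brownian class studied in \cite{Ang}. Lemma \ref{lem:paths}(ii) extends the absence of loops above levels proved in \cite{AD,DS}. Its proof is inspired by Sparre Andersen's rearrangement of a random walk.

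\bigskip

Here is the plan. Section \ref{sec:levy} gathers the properties of L\'evy processes that we need, and Section \ref{sec:trees} contains the combinatorics. The scaling limit is stated in Section \ref{sec:statement}. We prove tightness and rule out necks in Section \ref{sec:tight}, and we prove uniqueness in Section \ref{sec:unique}. Section \ref{sec:slice} deals with the family of \cite{DS}.

\section{Planar L\'evy processes}\label{sec:levy}

\subsection{Assumptions and bridges}

Let $W=(X,Y)$ be a L\'evy process in $\R^2$. We make four assumptions.
\begin{enumerate}[label=\textbf{(\Alph*)}]
\item For every $t>0$, $W_t$ has a bounded continuous density $p_t$.
\item For each of $X$ and $Y$, the point $0$ is regular for both $(0,\infty)$ and $(-\infty,0)$.
\item For every $t>0$, the conditional law of $X_t$ given $Y$ is almost surely atomless, and so is that of $Y_t$ given $X$.
\item The process $X$ has no Gaussian component.
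\end{enumerate}
We write $\sigma^2\ge0$ for the Gaussian coefficient of $Y$. The assumptions hold when $X$ and $Y$ are independent, non-monotone and strictly stable, with indices in $(0,2)$ and $(0,2]$. They also hold for isotropic stable processes of index in $(0,2)$. In that case (C) follows from the fact that, given $Y$, the horizontal components of the jumps are independent and have densities. Under (A), points are polar for $W$ \cite[Chapter II]{Ber}.

Fix $w\in\R^2$ with $p_1(w)>0$. Take a bridge of $W$ from $0$ to $w$ with duration $1$, and close it into a path indexed by the circle $\R/\mathbb Z$ by adding a jump $-w$ at time $0$. Let $\Wb$ be this path, started from an independent uniform time. We call it the \emph{closed bridge}. For $w=0$ it is the usual bridge. We also write $(X,Y)$ for its coordinates.

\subsection{Three path properties}

\begin{Lem}\label{lem:paths}
Almost surely, the following holds on every arc of length less than $1$.
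\begin{enumerate}
\item If $\tau$ is a jump time of $\Wb$, then $Y$ takes values on both sides of $Y_{\tau-}$ immediately before $\tau$, and on both sides of $Y_\tau$ immediately after $\tau$. The local minima of $Y$ are distinct.
\item There are no times $s<t$ such that $\Wb_{s-}=\Wb_t$ and $Y\ge Y_t$ on $[s,t]$.
\item Let $\tau$ be the time of a jump $(\beta_1,\beta_2)$ with $\beta_2>0$. Set $\Pi=X-(\beta_1/\beta_2)Y$ and
\[
\Lambda=\Big\{r\ge\tau:\ Y_r=\inf_{[\tau,r]}Y\ge Y_{\tau-}\Big\},\qquad \Lambda^\circ=\{r\in\Lambda:\ Y_r>Y_{\tau-}\}.
\]
There are no times $s<t$ in $\Lambda$ such that $\Pi_s=\Pi_t\le\inf_{\Lambda^\circ}\Pi$.
\end{enumerate}
\end{Lem}

The proof uses only (A), (B) and (C). The lemma therefore remains true after reversing time, changing signs or exchanging the coordinates.

\begin{proof}
On an arc of length less than $1$, the bridge is absolutely continuous with respect to the L\'evy process. We may thus work with a two-sided version of $W$, to which a jump $-w$ is added at time $0$.

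(i) The first claim follows from (B), the strong Markov property and time reversal. The second holds because the infima of $Y$ over two disjoint rational intervals differ by a variable with an atomless law.

(ii) Suppose that such a loop exists. Let $u=0$ if $0\in[s,t]$, and otherwise let $u$ be a rational point of $(s,t)$. The processes $W^+_a=W_{u+a}$ and $W^-_b=W_{(u-b)-}$ have independent increments, distributed as those of $W$ and $-W$ respectively, and they are independent of each other. The loop gives times $a,b$ with $W^+_a=W^-_b$, at which $Y^+$ and $Y^-$ are at their running infima, with a common value $h$. Polarity of points rules out $a=0$ and $b=0$.

Call a level \emph{special} for $W^\pm$ if it is a local minimum of $Y^\pm$, or the value of $Y^\pm$ just before or just after a jump of $W^\pm$. There are countably many special levels, and a given level is almost surely not special. By independence, no level is special for both processes. By symmetry we may assume that $h$ is not special for $W^-$. Then $W^-$ is continuous at $b$, and $Y^-$ stays above $h$ before $b$ and goes below $h$ immediately after.

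Fix $\eps>0$ and run the two processes alternately. The higher one is run until it passes below the height of the other one minus $\eps$, the other one being frozen meanwhile. Let $Z^\eps$ be the difference $W^+-W^-$, parametrised by the total time elapsed. By the strong Markov property, $Z^\eps$ is a copy of $W$ started from $W^+_0-W^-_0$.

When $W^+$ reaches time $a$, the process $W^-$ is frozen at a time $b_\eps$ which is not later than its first passage below $h-\eps$. If its height is at most $h+\eps$, then $b_\eps$ is within $o(1)$ of $b$ as $\eps\to0$. Otherwise the run of $W^+$ stops at $a$, and the next run takes $W^-$ through time $b$. In both cases $Z^\eps$ comes within $o(1)$ of the origin at a time $a+b+o(1)$.

By Fatou's lemma, for every $\eta>0$, the probability of a loop with $\delta<t-s<1/\delta$ is at most the probability that $Z^\eps$ comes within $\eta$ of the origin during $[\delta,1/\delta]$. The latter does not depend on $\eps$, and tends to $0$ with $\eta$ by polarity.

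(iii) Suppose that $s,t$ exist, and take rational numbers $s<\rho<\rho'<t$. Condition on $Y$ and on the increments of $X$ outside $[\rho,\rho']$. This determines the jumps before $\rho$ and their sets $\Lambda$. The set $\Lambda\setminus\Lambda^\circ$ has at most two points, since local minima are distinct. Now $\Pi_s$ is either the infimum of $\Pi$ over $\Lambda^\circ\cap[\tau,\rho]$ or its value at one of these two points. Likewise $\Pi_t$ is either the infimum over $\Lambda^\circ\cap[\rho',\infty)$ or the value at one of these points. So the equality $\Pi_s=\Pi_t$ forces $X_{\rho'}-X_\rho$ to lie in a countable set determined by the conditioning. This has probability zero by (C).
\end{proof}

\section{Flat disks and weighted trees}\label{sec:trees}

\subsection{Notation and setup}

\textbf{Flat disks.} Let $V=(v_1,\dots,v_n)$, $n\ge3$, be vectors $v_i=(x_i,y_i)$ with zero sum. For a set $A$ of indices we write $v_A=(x_A,y_A)=\sum_{i\in A}v_i$. We say that $V$ is \emph{generic} if $v_A$ is never parallel to $v_i$ for $i\notin A$ and $1\le|A|\le n-2$. After an arbitrarily small rotation, we can and will assume also that $x_A\ne0$ and $y_A\neq0$ for all proper non-empty sets $A$.

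A \emph{flat disk} with sides $V$ is a closed topological disk $D$, glued from finitely many Euclidean polygons, together with a continuous map $\Phi:D\to\R^2$. This map is an orientation-preserving isometry on each polygon and a local homeomorphism in the interior of $D$. The boundary is divided by $n$ \emph{vertices} into $n$ segments, the \emph{sides}, which are labelled by $1,\dots,n$ in some order. When the boundary is followed clockwise, the increment of $\Phi$ along side $i$ is $v_i$. The angles at the vertices are arbitrary positive numbers. Disks are considered up to isomorphism and up to translation of $\Phi$.

We equip $D$ with its intrinsic metric $d$. It is simply connected and locally CAT(0), hence CAT(0) \cite[Theorem II.4.1]{BH}. In particular, geodesics are unique, and the distance between two geodesics is a convex function of time.

\bigskip
\noindent\textbf{Chords and cuts.} A \emph{chord} is a horizontal segment of $D$ whose endpoints, and only those, are on the boundary. Since $y_A\ne0$, no chord joins two vertices. A chord which ends at a vertex is called a \emph{cut}. The cuts split $D$ into \emph{trapezoids}, some of which are triangles. Say that side $i$ is \emph{up} if $y_i>0$ and \emph{down} otherwise. Each trapezoid is bounded on the left by an up side and on the right by a down side, and each of its two horizontal edges contains exactly one vertex. The trapezoids and the cuts form a tree of degree at most $4$, which we call the \emph{dual tree}.

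Trapezoids are convex. So if the path of the dual tree from $p$ to $q$ crosses the cuts $c_1,\dots,c_k$, then
\begin{equation}\label{eq:dist}
d(p,q)=\min\Big\{\sum_{l=0}^k|z_{l+1}-z_l|\ :\ z_0=\Phi(p),\ z_{k+1}=\Phi(q),\ z_l\in\Phi(c_l)\Big\}.
\end{equation}

\bigskip
\noindent\textbf{Weighted trees.} A \emph{weighted tree} is a plane tree with \emph{nodes} $1,\dots,n$, in which every edge joins an up node to a down node and has a positive weight, the weights around node $i$ adding up to $|y_i|$. The weights are determined by the tree: the weight of an edge is $|y_A|$, where $A$ is the set of nodes on one side of it. This notion involves only the numbers $y_i$.

The \emph{contour} is the cyclic sequence of the corners of the tree. If $c,c'$ are two corners of node $i$, the \emph{bunch} $B=B(c,c')$ is the set of nodes of the subtrees which the contour visits from $c$ to $c'$. The edges from $i$ to $B$ have total weight $|y_B|$. Set
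\begin{equation}\label{eq:lambda}
\lambda(c,c')=\frac{\det(v_B,v_i)}{|y_i|}=\sgn(y_i)\,(x_B+\kappa x_i),\qquad\text{where }\kappa=\frac{|y_B|}{|y_i|}\in[0,1].
\end{equation}
This quantity is additive around $i$, its total over a full turn is zero, and it does not vanish for $c\neq c'$. So there is a unique corner $m_i$ of $i$ such that $\lambda(m_i,c)>0$ for all the other corners $c$ of $i$. We call $m_i$ the \emph{mark} of $i$.

\subsection{From disks to trees}

\begin{Prop}\label{prop:bij}
Flat disks with sides $V$ are in bijection with weighted trees. The trapezoids correspond to the edges, and their heights to the weights. The sides appear along the boundary in the order in which the marks appear along the contour. The cuts correspond to the unmarked corners. The cut at a corner $c$ of $i$ has length $\lambda(m_i,c)$, and joins side $i$ to the vertex which lies between the marks that precede and follow $c$.
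\end{Prop}

\begin{proof}
Given $D$, draw the middle chord of each trapezoid, and view it as an edge between the two sides that it joins. Each region delimited by these chords contains exactly one vertex of $D$, so there are $n-1$ edges. The boundary of this region links the two sides adjacent to the vertex by a path of edges. The graph is thus connected, and it is a weighted tree.

All the corners of $i$ but one lie between two consecutive trapezoids, and correspond to cuts. Call $m$ the remaining one. Since the edges do not cross, the sides are ordered as these remaining corners are along the contour. The cut at $c$ closes a boundary arc made of the final portion $\kappa v_i$ of side $i$ and of the sides in $B(m,c)$. The disk lies to the right of an up side and to the left of a down side, so the length of the cut is $\lambda(m,c)$. This is positive, whence $m=m_i$.

Conversely, given a weighted tree, draw the closed polygonal line whose steps come in the order of the marks. Divide side $i$ into portions according to the weights of its edges, the edge which follows $m_i$ in the contour receiving the last portion. Each of the two banks of an edge $\{i,j\}$ lies between two consecutive marks, and so determines a vertex of the line. By \eqref{eq:lambda}, this vertex is at the same height as the corresponding ends of the portions of $i$ and $j$. By the definition of the marks, it lies weakly to the right of the up portion and to the left of the down portion. The two portions therefore bound a trapezoid. It is not reduced to a segment, because $i$ and $j$ are not both leaves.

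Glue these $n-1$ trapezoids along the $n-2$ cuts given by the unmarked corners. The gluing pattern is connected, so it is a tree. The result is a disk with all the endpoints of the cuts on its boundary, that is, a flat disk with sides $V$. The two constructions are inverse to each other.
\end{proof}

We shall identify cuts with unmarked corners. A geodesic crosses a chord at most once. Hence, if $S$ is the set of sides of a boundary arc between two vertices, then
\begin{equation}\label{eq:vert}
\text{\parbox{0.8\textwidth}{the total variation of the height along the geodesic between these vertices is the total weight of the edges joining $S$ to its complement.}}
\end{equation}

\subsection{From trees to excursions}

Root the tree at an edge, and start the contour by exploring the subtree of its up endpoint. Along the contour we list the nodes in two ways. The \emph{first listing} writes each up node at its first corner and each down node at its last corner. The \emph{second listing} does the opposite. A listing defines a walk with steps $v_i$.

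\begin{Prop}\label{prop:code}
The first listing is a bijection between rooted weighted trees and the orderings of $V$ whose walk stays strictly in the upper half-plane between its endpoints. In particular there are $(n-2)!$ flat disks with sides $V$. For a uniform rooted tree, each of the two listings is a uniform cyclic order.
\end{Prop}

\begin{proof}
Call a sequence of steps \emph{rising} if its heights satisfy start $<$ end $<$ all others, and \emph{falling} if they satisfy end $<$ start $<$ all others. By cutting at successive minima, a rising sequence is in a unique way an up step followed by falling sequences. Symmetrically, a falling sequence is a concatenation of rising sequences followed by a down step. An excursion, cut at its lowest inner point, is a rising sequence followed by a falling one. These are exactly the recursive descriptions of the subtree of an up node, of the subtree of a down node, and of the rooted tree.

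Each of the $(n-1)!$ cyclic orders gives one excursion, and each tree has $n-1$ edges, whence the count. Finally, the second listing is, as a cyclic order, the reversal of the first listing of the mirror image of the tree.
\end{proof}

In the first listing, the corners of an up node $i$ are the end of step $i$ and the subsequent times at which the height reaches a new minimum while still being above the start of step $i$. Down nodes are described by time reversal.

For a function $f$ on the nodes, let $S_1^f(c)$ and $S_2^f(c)$ be the sums of $f$ over the nodes listed up to the corner $c$. Only the ancestors of $c$ have corners on both sides of $c$. So, up to the term coming from the node of $c$,
\begin{equation}\label{eq:anc}
S^f_1(c)-S_2^f(c)=\sum_{i\text{ ancestor of }c}\sgn(y_i)f_i .
\end{equation}

\begin{Lem}\label{lem:depth}
In a uniform rooted tree, the maximal number of ancestors of a node is $o(n)$ in probability.
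\end{Lem}

\begin{proof}
Up and down ancestors alternate, so \eqref{eq:anc} with $f=1$ shows that $|S_1^1-S_2^1|\le2$. In a uniform cyclic order, the number of up nodes among $k$ consecutive ones is $kn_+/n+o(n)$ uniformly, where $n_+$ is the number of up nodes. Taking for $f$ the indicator of the up nodes, we see that there are $o(n)$ up ancestors.
\end{proof}

We define the \emph{time} of a corner $c$ as $S_1^1(c)/n$. By the lemma, counting instead with the second listing or with the marks changes it by $o(1)$.

\section{The scaling limit}\label{sec:statement}

A \emph{developed space} is a compact metric space $(E,d)$ with a $1$-Lipschitz map $\Phi:E\to\R^2$, defined up to translation. The distance $\Delta(E,E')$ between two of them is the infimum, over all correspondences between $E$ and $E'$, of
\[
\sup\Big(\big|d(p,q)-d'(p',q')\big|+\big|(\Phi(p)-\Phi(q))-(\Phi'(p')-\Phi'(q'))\big|\Big),
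\]
where the supremum is over corresponding pairs $(p,p')$ and $(q,q')$. This dominates the Gromov--Hausdorff distance. By the Arzel\`a--Ascoli theorem, a set of developed spaces is relatively compact if and only if the underlying metric spaces are.

Let $V_n$ be a random generic family of $n$ vectors with zero sum, where $n$ ranges over an infinite set of integers. We call $(V_n)$ \emph{admissible} if the walk obtained by ordering $V_n$ uniformly at random, with time rescaled to $[0,1]$, converges in law to $\Wb$ in the Skorokhod topology. Given $V_n$, let $D_n$ be a uniform flat disk with sides $V_n$.

\begin{Thm}\label{thm:main}
Assume \emph{(A)--(D)}. There is a random developed space $\Db$, whose law depends only on that of $\Wb$, such that for every admissible sequence $(V_n)$,
\[
D_n\xrightarrow[n\to\infty]{}\Db\qquad\text{in law, for the distance }\Delta .
\]
Almost surely, $\Db$ is a compact \emph{CAT(0)} space, and the points having a neighbourhood which $\Phi$ maps isometrically onto a Euclidean disc form a dense open set.
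\end{Thm}

We call $\Db$ the \emph{L\'evy flat disk} associated with $\Wb$. Some comments are in order before the proof.

\begin{Rk}
\begin{enumerate}
\item The increments of the bridge over a regular grid, together with $-w$ if $w\neq0$, form an admissible sequence. For $w=0$ one may also take independent vectors with a bounded density in the strict domain of attraction of a stable process, conditioned to have zero sum and rescaled. This follows from Gnedenko's local limit theorem.
\item Every rotation which preserves the law of $\Wb$ preserves that of $\Db$. In particular, for $w=0$ the isotropic stable processes give rotationally invariant surfaces.
\item We do not prove that $\Db$ is homeomorphic to a closed disk, and we do not describe its conformal structure. The case where both coordinates have a Gaussian component is not covered.
\end{enumerate}
\end{Rk}

\section{Tightness and absence of necks}\label{sec:tight}

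In this section $(V_n)$ is admissible, and $C$ denotes an absolute constant. We say that a property holds \emph{with high probability} for a small (or large) parameter if the $\liminf$ of its probability as $n\to\infty$ can be made arbitrarily close to $1$ by the choice of this parameter. Everything below holds equally for the vertical chords of $D_n$.

\subsection{Short arcs}

Fix $\eps>0$. Call a side, a node or a step \emph{long} if $|v_i|\ge\eps$, and \emph{short} otherwise. Both listings converge, as cyclic walks, to the c\`adl\`ag path $\Wb$. Hence, with high probability for small $\delta$:
\begin{equation}\label{eq:mod}
\text{\parbox{0.8\textwidth}{in either listing, any run of at most $2\delta n$ consecutive steps contains at most one long step, and its short steps have a sum of norm at most $2\eps$.}}
\end{equation}

\begin{Lem}\label{lem:arcs}
With high probability for small $\delta$, every boundary arc of $D_n$ made of at most $\delta n$ sides, all of them short, has diameter at most $C\eps$.
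\end{Lem}

\begin{proof}
By symmetry between the coordinates, it is enough to bound the weight in \eqref{eq:vert} by $C\eps$ for the set $S$ of sides of such an arc. This is the set of nodes marked in an interval $I$ of the contour. By Lemma \ref{lem:depth}, each listing writes at most $2\delta n$ nodes during $I$. Let $\gamma$ be the path of the tree between the nodes at which $I$ starts and ends. A node outside $\gamma$ has all its corners in $I$, or none. So an edge between $S$ and its complement either is incident to a short node of $\gamma$, or joins a long node of $\gamma$ to a subtree contained in $S$.

The path $\gamma$ consists of at most two ancestral segments, whose ends have corners in $I$. Apply \eqref{eq:anc} with $f_i=y_i\mathbf 1_{i\text{ short}}$ and use \eqref{eq:mod}. This shows that the sum of $|y_i|$ over the short nodes of $\gamma$ is at most $C\eps$.

Apart from the ends of these segments, every node of $\gamma$ has its first or its last corner in $I$, and so is written during $I$ by one of the listings. Thus $\gamma$ has at most six long nodes. At each of them, the subtrees contained in $S$ form a bunch $B$, which is a run of short steps. The edges leading to it have total weight $|y_B|\le2\eps$.
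\end{proof}

\begin{Cor}\label{cor:tight}
The sequence $(D_n)$ is tight. For each $\eta>0$, so is the maximal number $N(\eta)$ of boundary arcs with disjoint interiors whose endpoints have images at distance at least $\eta/4$.
\end{Cor}

\begin{proof}
The number and the lengths of the long sides are tight. By Lemma \ref{lem:arcs}, the boundary is thus a union of a tight number of arcs of diameter at most $C\eps$. This gives the second claim. Every point of $D_n$ lies on a geodesic between two boundary points. By convexity of the metric, it is within $C\eps$ of a geodesic between two endpoints of these arcs. So the diameter and the covering numbers of $D_n$ are tight.
\end{proof}

\subsection{The core}

Call a corner $c$ of $i$ a \emph{$\delta$-cut} if the two bunches $B(m_i,c)$ and $B(c,m_i)$ both have at least $\delta n$ nodes. Equivalently, the cut has at least $\delta n$ trapezoids on each side. The $\delta$-cuts form a connected part of the dual tree, which is non-empty for $\delta\le\frac15$ and large $n$. The \emph{$\delta$-core} is the union of the trapezoids adjacent to a $\delta$-cut.

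\begin{Prop}[No necks]\label{prop:neck}
Fix $\delta>0$. With high probability for small $\eta$, every $\delta$-cut has length at least $\eta$.
\end{Prop}

\begin{proof}
By Skorokhod's theorem we may assume that the first listing converges almost surely, as a cyclic walk, to a path which satisfies Lemma \ref{lem:paths}. Suppose that, along a subsequence, there are $\delta$-cuts $c$ with length tending to $0$. We shall reach a contradiction.

By time reversal we may assume that the node $i$ of $c$ is up. One of the two bunches between $c$ and $m_i$, say $B$, avoids the root edge. It is the part of the walk between the times $s_n<t_n$ of these two corners, and $x_B+\kappa x_i\to0$ by \eqref{eq:lambda}. Extracting again, we have $s_n\to s$ and $t_n\to t$ with $\delta\le t-s\le1-\delta$. Also the time of step $i$ tends to some $\tau\le s$, and $v_i$ tends to a vector $\beta$, which is either zero or the jump of $\Wb$ at $\tau$.

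Suppose first that $\beta_2=0$. The heights at all the corners of $i$ have the same limit $h$, and $Y\ge h$ on $[\tau,t)$. By Lemma \ref{lem:paths}(i), $\beta=0$. Hence $v_B\to0$. By Lemma \ref{lem:paths}(i) again, the positions of the walk at $s_n$ and $t_n$ tend to $\Wb_{s-}$ and $\Wb_t$. This contradicts Lemma \ref{lem:paths}(ii).

Suppose now that $\beta_2>0$, and use the notation of Lemma \ref{lem:paths}(iii). By Lemma \ref{lem:paths}(i), if the time of a corner of $i$ tends to $r$, then $r\in\Lambda$ and the position of the walk at this corner tends to $\Wb_r$.

Conversely, every $r\in\Lambda^\circ$ is a limit of times of corners. Indeed, take $r'$ slightly larger than $r$. The time at which the walk is lowest between step $i$ and time $r'$ is a corner of $i$. Its limit points lie in $[r,r']$, since otherwise $Y$ would have two equal local minima. It remains to let $r'\downarrow r$.

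By \eqref{eq:lambda}, the mark minimises the abscissa minus $x_i/y_i$ times the height over the corners of $i$. The corner $c$ achieves this minimum up to $o(1)$. In the limit, $\Pi_s=\Pi_t\le\inf_{\Lambda^\circ}\Pi$, which contradicts Lemma \ref{lem:paths}(iii).
\end{proof}

\begin{Lem}\label{lem:core}
Fix $\eps>0$. With high probability for small $\delta$, each part of $D_n$ outside the $\delta$-core is within distance $C\eps$ of the cut which separates it from the core.
\end{Lem}

\begin{proof}
Such a part is bounded by a cut $c$ at some node $i$, by a portion of side $i$, and by the sides in a bunch $B$ with $|B|<\delta n$. We claim that $B\cup\{i\}$ contains at most one long side. By \eqref{eq:mod}, $B$ does not contain two.

Suppose that $i$ and some $j\in B$ are long along a subsequence with $|B|/n\to0$, and assume that $i$ is up. In the limit the first listing starts at the minimum of $Y$, which is not a jump time. So a positive proportion of the steps come before step $i$, and $B$ avoids the root edge. Then $B$ starts at a corner of $i$, which is $o(n)$ steps before $j$. If $\tau_i<\tau_j$ are the times of the two limiting jumps, we get $Y\ge Y_{\tau_j-}$ on $[\tau_i,\tau_j)$. This contradicts Lemma \ref{lem:paths}(i), and proves the claim.

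By Lemma \ref{lem:arcs}, the boundary of the part thus consists of $c$, at most one segment, and two arcs of diameter at most $C\eps$ which end on $c$. The $C\eps$-neighbourhood of $c$ is convex. It therefore contains this boundary, and then the whole part.
\end{proof}

The next lemma is deterministic. It says that a path through wide cuts can turn back only a bounded number of times.

\begin{Lem}\label{lem:channel}
Let $c_1,\dots,c_k$ be the successive cuts on a path of the dual tree. Assume that they all have length at least $\eta$, and write $N=N(\eta)$.
\begin{enumerate}
\item There are points $g_l\in\Phi(c_l)$, at distance at least $\eta/4$ from the ends of $\Phi(c_l)$, whose abscissa changes at most $N$ times as $l$ varies.
\item Let $S$ be the set of nodes marked along the contour between $c_1$ and $c_k$, and let $\gamma$ be the path of the weighted tree between their nodes. All but at most $N$ edges of $\gamma$ have exactly one end in $S$.
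\end{enumerate}
\end{Lem}

\begin{proof}
The endpoints of the cuts move monotonically along two disjoint boundary arcs. Group the cuts into blocks, starting a new block whenever the image of an endpoint has moved by more than $\eta/4$ since the beginning of the current block. There are at most $N+1$ blocks. For (i), use in each block the abscissa of the midpoint of its first cut.

The dual path goes around each node of $\gamma$ on the side which does not contain the mark. If both ends of an edge of $\gamma$ are in $S$, or both are outside $S$, then the dual path enters and leaves the corresponding trapezoid through the same horizontal edge. It does so by two cuts which point in opposite directions from a common vertex. These cuts belong to different blocks, which gives (ii).
\end{proof}

\begin{Prop}\label{prop:flat}
Every subsequential limit of $(D_n)$ has the properties listed in the last sentence of Theorem \ref{thm:main}.
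\end{Prop}

\begin{proof}
The CAT(0) property passes to Gromov--Hausdorff limits. If a point of $D_n$ is at distance at least $r$ from the boundary, then $\Phi$ maps its ball of radius $r$ isometrically onto a Euclidean disc, and this also passes to the limit. So it is enough to show that, with high probability for small $r$, every point $p$ of $D_n$ is within $C\eps$ of such a point.

Work on the event $\diam D_n\le R$. By Proposition \ref{prop:neck} and Lemma \ref{lem:core} for vertical chords, $p$ is within $C\eps$ of a trapezoid adjacent to a vertical cut of length at least $\eta$. By convexity of this trapezoid, $p$ is within $C\eps$ of a vertical segment $J$ of length $l=\eps\eta/R$.

Now apply the same results to horizontal chords, with $C\eps$ replaced by $l/100$. We obtain $\delta'$ and $\eta'$ such that the middle third of $J$ lies in the $\delta'$-core, and every cut crossed by the middle half of $J$ has length at least $\eta'$. In a trapezoid the length of the chords is an affine function of the height. So every chord through the middle third of $J$ has length at least $\eta''=\eta'l/(100R)$.

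By the argument of Lemma \ref{lem:channel}, there is a piece of $J$ of length at least $l/(3N(\eta'')+3)$ along which the endpoints of these chords move by at most $\eta''/4$. On one side of this piece, $D_n$ contains a rectangle of width $\eta''/4$. A point of this rectangle close to the middle of the piece does the job.
\end{proof}

\section{Uniqueness of the limit}\label{sec:unique}

We say that two admissible sequences are \emph{equivalent} if the Prokhorov distance between the laws of their disks tends to $0$. Their cardinalities may differ. By Corollary \ref{cor:tight} and Proposition \ref{prop:flat}, Theorem \ref{thm:main} will follow once we know that any two admissible sequences are equivalent.

\subsection{Changing one coordinate}

\begin{Prop}\label{prop:stab}
For each $n$, let $(x_i,y_i)_{i\le n}$ and $(x'_i,y_i)_{i\le n}$ be two random sequences with the same vertical components. Assume that each of them is exchangeable and admissible. Read cyclically as first listings, they define the same weighted tree, and two uniform disks $D$ and $D'$. Set $\zeta_i=x_i-x_i'$, and assume that the following quantities tend to $0$ in probability:
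\begin{enumerate}[label=\emph{(\alph*)}]
\item the maximum of $|\zeta_A|$ over all runs $A$ of consecutive steps;
\item for each $\delta>0$, the maximum of $\big|\sum_{i\in\gamma}\sgn(y_i)\zeta_i\big|$ over the paths $\gamma$ of the tree all of whose edges have at least $\delta n$ nodes on each side.
\end{enumerate}
Then $\Delta(D,D')\to0$ in probability. The same holds with the coordinates exchanged.
\end{Prop}

\begin{proof}
Fix $\eps>0$. By Section \ref{sec:tight}, we can choose $\delta,\eta,N,R$ such that the following holds with high probability. The $3\delta$-cores of $D$ and $D'$ are $\eps$-dense. The $\delta$-cuts of $D$ have length at least $\eta$. The number $N(\eta)$ of $D$ is at most $N$, and both diameters are at most $R$. We argue on this event, and we let $\vartheta$ be the larger of the quantities in (a) and (b).

\medskip
\noindent$\rhd$ \textsc{Marks and lengths.} By \eqref{eq:lambda}, $|\lambda-\lambda'|\le2\vartheta$. Since $\lambda(m_i,m_i')\ge0\ge\lambda'(m_i,m_i')$, we get $\lambda(m_i,m_i')\le2\vartheta$. Therefore $\lambda(m_i,c)$ and $\lambda'(m_i',c)$ differ by at most $4\vartheta$ for every corner $c$ of $i$.

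For large $n$ we have $2\vartheta<\eta$, so that $m_i'$ is not a $\delta$-cut of $D$. In other words,
\begin{equation}\label{eq:marks}
\text{one of the two bunches between $m_i$ and $m_i'$ has fewer than $\delta n$ nodes.}
\end{equation}
Consequently every $2\delta$-cut of $D$ is a cut of $D'$, and every $3\delta$-cut of $D'$ is a $2\delta$-cut of $D$. Let $K$ be the $2\delta$-core of $D$, and let $K'$ be the union of the trapezoids of $D'$ given by the same edges. These sets are $\eps$-dense, and they are glued in the same way. To $p\in K$ we associate the point $p'$ of the same trapezoid in $K'$ with the same relative height and the same relative position on its chord.

\medskip
\noindent$\rhd$ \textsc{Positions.} Let $c,\tilde c$ be two $2\delta$-cuts of $D$. An interval of the contour which runs between $m_i$ and another corner of $i$, and which contains a $2\delta$-cut in its interior, encloses at least $2\delta n$ nodes. By \eqref{eq:marks}, the pair $\{c,\tilde c\}$ never separates $m_i$ from $m_i'$. So the same set $S$ of nodes is marked between $c$ and $\tilde c$ in both disks. The displacement between the vertices at which these cuts end is $v_S$ in $D$, and $v_S-(\zeta_S,0)$ in $D'$.

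Let $S_1$ be the run of nodes written between $c$ and $\tilde c$ by the first listing. The sets $S$ and $S_1$ differ only on the path $\gamma$ between the nodes of $c$ and $\tilde c$. Along $\gamma$, membership in $S_1$ alternates except at $C$ edges. Membership in $S$ alternates except at $N$ edges, by Lemma \ref{lem:channel}(ii). So $\zeta_S-\zeta_{S_1}$ is a signed sum of at most $N+C$ terms of the form appearing in (b), and $|\zeta_S|\le C(N+1)\vartheta$.

Together with the bound on lengths, this shows that after a translation
\[
|\Phi(p)-\Phi'(p')|\le\vartheta':=C(N+1)\vartheta\qquad\text{for all }p\in K,
\]
and that the two points have the same height.

\medskip
\noindent$\rhd$ \textsc{Distances.} Let $p,q\in K$. Formula \eqref{eq:dist} involves the same cuts $c_1,\dots,c_k$ for $d(p,q)$ and for $d'(p',q')$, and these are $2\delta$-cuts of $D$. Let $(z_l)$ be optimal in $D$. Let $(g_l)$ be given by Lemma \ref{lem:channel}(i), completed by $g_0=\Phi(p)$ and $g_{k+1}=\Phi(q)$. The polygonal line $(g_l)$ has the same heights as $(z_l)$, so its length is at most $(N+3)R$.

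Set $s=8\vartheta'/\eta$, which is less than $1$ for large $n$. For $1\le l\le k$, the point $(1-s)z_l+sg_l$ lies in $\Phi(c_l)$, at distance at least $2\vartheta'$ from its ends. It therefore lies in $\Phi'(c_l)$. By convexity of the length,
\[
d'(p',q')\le d(p,q)+s(N+3)R+2\vartheta'.
\]
For large $n$, the points $g_l$ are at distance at least $\eta/8$ from the ends of $\Phi'(c_l)$. The same argument then gives the reverse inequality, with the same order of error.

Since $\vartheta'\to0$, we conclude that $\Delta(D,D')\le C\eps+o(1)$ with high probability.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first explain how to equalise the number of sides and to restore genericity. By a \emph{noise} we mean a family of independent centred Gaussian vectors conditioned to have zero sum.

\begin{Lem}\label{lem:pad}
Let $V$ be a fixed generic family. Add to it finitely many zero vectors, and then add a noise of size $\eps$ to the whole family. As $\eps\to0$, the uniform disk with the resulting sides converges in law to the uniform disk with sides $V$.
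\end{Lem}

\begin{proof}
Use the same cyclic order for the old sides in both families. For small $\eps$, every edge of the old tree is still present, with almost the same weight. The new tree is thus the old one with subtrees of vanishing weight grafted on its corners. By \eqref{eq:lambda}, the mark of an old node stays in its old corner.

So the new disk consists of slight deformations of the old trapezoids, of trapezoids of vanishing height inserted along the old cuts, and of pieces of vanishing diameter. The claim follows from \eqref{eq:dist}.
\end{proof}

An admissible sequence is therefore equivalent to any sequence obtained by adding zero vectors and a small enough noise. The latter sequence is admissible, since the new steps are spread uniformly among the old ones.

\begin{Lem}\label{lem:l2}
If $(V_n)$ and $(V_n')$ are admissible and can be coupled so that $\sum_i|v_i-v_i'|^2\to0$ in probability, then they are equivalent.
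\end{Lem}

\begin{proof}
Adding a small noise to $V_n'$, we may assume that the family $V_n''=(x_i',y_i)$ is generic. Order the three families by the same uniform permutation. If numbers $\zeta_i$ with zero sum are added in a uniform order, the maximum of the squared partial sums has mean at most $C\sum\zeta_i^2$. This follows from Doob's inequality for the $k$-th partial sum divided by $n-k$, applied to each half of the sequence.

Hence $(V_n'')$ is admissible, and condition (a) of Proposition \ref{prop:stab} holds for $V_n$ and $V_n''$. The second listing is also a uniform cyclic order, so (b) follows from \eqref{eq:anc} with $f=\zeta$. Thus $(V_n)$ and $(V_n'')$ are equivalent. Exchanging the coordinates, so are $(V_n'')$ and $(V_n')$.
\end{proof}

Now let $V$ and $\widetilde V$ be the general terms of two admissible sequences, with cardinalities $n$ and $\tilde n$. We couple them so that their walks converge almost surely to the same path $\Wb$. We use the limit theorem for exchangeable sums \cite[Theorem 16.23]{Kal}. It states that convergence of a real exchangeable walk with steps $\xi_i$ entails that of the measure $\sum\xi_i^2\delta_{\xi_i}$. The limit is the corresponding measure for the jumps of the limiting process, plus an atom at $0$ equal to its Gaussian coefficient.

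Select in each family the sides which converge to the jumps of $\Wb$ larger than a threshold. If the threshold tends to $0$ slowly enough, then the following holds in probability. The number of selected sides is $o(n\wedge\tilde n)$. The selected sides of $V$ and $\widetilde V$ are at $\ell^2$-distance $o(1)$. In each family the remaining sides satisfy
\begin{equation}\label{eq:rest}
\max|v_i|\to0,\qquad\sum x_i^2\to0,\qquad\sum y_i^2\to\sigma^2 .
\end{equation}
This is the only place where we use (D).

Let $M=n\vee\tilde n$. We build three families of $M$ vectors, each with zero sum.
\begin{itemize}
\item The family $\mathcal A$ consists of the selected sides of $V$, completed by equal vectors which cancel their sum.
\item The family $\mathcal G$ consists of the vectors $(0,y_i-\bar y)$ for the remaining sides of $V$, where $\bar y$ is the mean of their vertical components, completed by zero vectors.
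\item The family $\widetilde{\mathcal G}$ is defined in the same way from $\widetilde V$.
\end{itemize}
By the Cauchy--Schwarz inequality, the cancelling vectors and the corrections $\bar y$ have vanishing $\ell^2$-norm. So $V$, completed by zero vectors, is at $\ell^2$-distance $o(1)$ from $\mathcal A\cup\mathcal G$. Likewise $\widetilde V$ is at $\ell^2$-distance $o(1)$ from $\mathcal A\cup\widetilde{\mathcal G}$. By Lemmas \ref{lem:pad} and \ref{lem:l2}, it remains to compare these two unions, after making them generic by a small noise.

We order them as follows. The vectors of $\mathcal A$ receive the same uniform positions in both sequences. By \eqref{eq:rest} and the invariance principle for sampling without replacement \cite[Theorem 24.1]{Bil}, the partial sums of $\mathcal G$ and of $\widetilde{\mathcal G}$ in uniform order both converge to $\sigma$ times a vertical Brownian bridge. We can thus fill in the other positions by uniform orderings of $\mathcal G$ and $\widetilde{\mathcal G}$, coupled so that their partial sums are uniformly close. We make $\mathcal A$ generic by a small noise. Then we add, position by position, the same much smaller noise to both sequences.

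The two sequences are exchangeable and admissible, and they have the same horizontal components. We apply Proposition \ref{prop:stab} with the coordinates exchanged. Condition (a) holds by construction.

For (b), note that the weights of the tree now come from the horizontal components. An edge incident to a node outside $\mathcal A$ has a weight of the order of the second noise. Since $\mathcal A$ is generic, one side of this edge contains no node of $\mathcal A$. This side is a run of consecutive steps, so it has $o(M)$ nodes in probability, uniformly over all such edges. Hence a path in (b) either is a single node, which is covered by (a), or consists of nodes of $\mathcal A$, on which the two sequences agree. So (b) holds, the two admissible sequences are equivalent, and Theorem \ref{thm:main} is proved. \qed

\section{Slicing the stable-Brownian disks}\label{sec:slice}

\subsection{Notation and result}

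Let $X$ be a strictly $\alpha$--stable process with $\alpha\in(1,2)$, and let $Y$ be an independent standard Brownian motion. Fix $z\ne0$. We recall the law $\gamma_z^\alpha$ of the half-planar excursion with displacement $z$ from \cite[Section 6.1]{DS}. Its duration has a density proportional to $p_t(z,0)/t$. Given the duration, its real part is a bridge of $X$ from $0$ to $z$, and its imaginary part is an independent Brownian excursion.

For $a>0$, let $\Xb(a)$ be the sequence of the displacements of its sub-excursions above height $a$, ranked by decreasing absolute value. This is the signed growth-fragmentation of \cite[Section 6]{DS}, where its law is made explicit in the spectrally negative case.

\bigskip
\noindent\textbf{Boltzmann disks.} For $L\ge1$, consider the flat disks with one side equal to $(-z,0)$, called the \emph{base}, and give each of the other sides the weight $p_{1/L}(v)\,\mathrm dv$. Let $D^{(L)}$ be sampled proportionally to these weights. By Proposition \ref{prop:code}, the number $n\geq2$ of other sides has a law proportional to $p_{n/L}(z,0)/n$. Given $n$, these sides are the increments of a bridge of duration $n/L$, and the disk is uniform.

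Hence $n/L$ converges in law to the duration under $\gamma_z^\alpha$. By Theorem \ref{thm:main}, $D^{(L)}$ converges in law to a L\'evy flat disk with this random duration.

The \emph{depth} of a point is the total variation of the height along a geodesic from the base to this point. It is constant on each chord. The \emph{signed length} of a chord is its length, counted positively if the part of the disk that it separates from the base starts above the chord, and negatively if it starts below. Let $\Xb^{(L)}(a)$ be the sequence of the signed lengths of the chords at depth $a$, ranked by decreasing absolute value and completed by zeros.

\begin{Thm}\label{thm:slice}
For all $a_1,\dots,a_k>0$, as $L\to\infty$,
\[
\big(\Xb^{(L)}(a_1),\dots,\Xb^{(L)}(a_k)\big)\longrightarrow\big(\Xb(a_1),\dots,\Xb(a_k)\big)\quad\text{under }\gamma_z^\alpha ,
\]
in law for the supremum norm on sequences.
\end{Thm}

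\begin{Rk}
For $z>0$, removing the negative masses together with their progeny now has a geometric meaning. It amounts to keeping the part of the disk that can be reached from the base without ever moving down. When $X$ is spectrally negative, it is shown in \cite{DS} that the remaining masses form the growth-fragmentation of \cite{BBCK} with $\theta=\alpha/2$.
\end{Rk}

\subsection{Proof of Theorem \ref{thm:slice}}

We condition on $n$ and assume that $n/L$ converges, say to $1$. After a very small rotation the base is a leaf of the tree, and we root the tree at its edge. Apart from the base, the first listing is then the bridge of the other steps, shifted at its lowest point. By Vervaat's theorem \cite{Ver}, it converges to $(X,H)$, where $X$ is a stable bridge from $0$ to $z$ and $H$ is an independent Brownian excursion. We may assume that the convergence is almost sure. Note that $\mu:=\max|y_i|$ tends to $0$.

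\medskip
\noindent$\rhd$ \textsc{The two listings have opposite heights.} Let $c$ be the first corner of a uniform node. For an ancestor $i$ of $c$, let $l_i$ and $r_i$ be the total weights of the edges which leave the ancestral line at $i$ before and after $c$. The weights of the edges of the line cancel in pairs, so that
\[
S_1^y(c)+S_2^y(c)=\sum_{i\text{ ancestor of }c}\sgn(y_i)(r_i-l_i)+O(\mu).
\]
Given the tree without its cyclic orders, these orders are independent and uniform. The terms of the sum are then independent and symmetric. Their total variance is at most $\mu\sum|y_i|$, where the sum is over the ancestors, and this sum is tight by \eqref{eq:anc}. So $S_1^y(c)+S_2^y(c)\to0$ in probability. Both processes are tight in the space of continuous functions, and the time of $c$ is asymptotically uniform. Hence $S_1^y+S_2^y\to0$ uniformly.

\medskip
\noindent$\rhd$ \textsc{Depth is height.} We claim that, uniformly over all chords, the depth of a chord ending on side $i$ is $S_1^y(c)+o(1)$, where $c$ is any corner of $i$.

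Follow the ancestral line of $i$. By \eqref{eq:vert}, up to $O(\mu)$, the depth is a sum of local terms along this line. Each node contributes the weight of the edges which leave the line on the side opposite to its mark. Each edge of the line contributes its own weight if the marks of its two ends are on opposite sides.

Consider a stretch on which the marks alternate sides. They lie either on the same sides as in the first listing, or on the same sides as in the second one. Accordingly, the contribution of the stretch is the increment of $S_1^y$ or of $-S_2^y$, up to $O(\mu)$. By the previous step, it is the increment of $S_1^y$ up to $o(1)$ in both cases.

By Proposition \ref{prop:neck} and Lemma \ref{lem:channel}(ii), the part of the line inside the $\delta$-core consists of a tight number of such stretches. The two remaining parts contribute little to the depth by Lemma \ref{lem:core}, and little to $S_1^y$ by the continuity of $H$. Letting $\delta\to0$ proves the claim.

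\medskip
\noindent$\rhd$ \textsc{Chords are sub-excursions.} Fix $a>0$. Almost surely, $a$ is neither a local extremum of $H$ nor the value of $H$ at a jump time of $X$. Take a chord at depth $a$, between sides $i$ and $j$, and let $s_n\le t_n$ be the times of the marks of $i$ and $j$.

The whole sides which the chord separates from the base form subtrees of $i$ and $j$, and they are listed between $s_n$ and $t_n$. So the signed length of the chord is the horizontal increment of the walk between these times, up to $O(|x_i|+|x_j|)$. This error tends to $0$, because $X$ does not jump at height $a$.

By the previous step, every limit point $(s,t)$ of $(s_n,t_n)$ satisfies $H_s=H_t=a=\min_{[s,t]}H$. If $s=t$, the signed length tends to $0$. Otherwise $(s,t)$ is an excursion interval of $H$ above $a$, and the signed length tends to $X_t-X_s$.

Conversely, let $(s,t)$ be an excursion interval above $a$, and take a side whose mark has time $\frac{s+t}2+o(1)$. For large $n$ its depth exceeds $a$, so exactly one chord at depth $a$ separates it from the base. The times of this chord tend to $(s,t)$. Any chord at depth $a$ whose times tend to $(s,t)$ separates the same side from the base, and is therefore the same chord.

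So the chords at depth $a$ whose lengths do not vanish are in one-to-one correspondence with the sub-excursions above $a$, and their signed lengths converge to the displacements. This holds simultaneously for $a_1,\dots,a_k$, which proves the theorem. \qed

\end{document}
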